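\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Mod}{{\rm Mod}}
\newcommand{\PMod}{{\rm PMod}}
\newcommand{\CP}{\mathcal{CP}}
\newcommand{\Disk}{{\rm Disk}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calu}{\mathcal{U}}

\begin{document}

\title{The coarse co-Hopfian property of surface braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $N$ be closed orientable surfaces of genus at least 2, and let $n\geq m\geq 2$.
We describe all coarse embeddings of the braid group with $n$ strands on $M$ into the braid group with $m$ strands on $N$.
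They exist only when $n=m$ and the surfaces are homeomorphic, and each of them lies at bounded distance from an isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be a closed orientable surface $\bar S$ of genus $g\geq 2$ with $p$ marked points, and let $\Mod^*(S)$ be its extended mapping class group.
Forgetting the marked points maps the pure mapping class group $\PMod(S)$ onto $\Mod(\bar S)$.
The kernel $P(S)$ is the pure braid group with $p$ strands on $\bar S$ (see \cite{birman}).
For $p\geq 2$, Kida and Yamagata proved that the isomorphisms between finite index subgroups of $P(S)$ are conjugations by elements of $\Mod^*(S)$ \cite{ky-comm}.
They then proved the same for injective homomorphisms from such subgroups into $P(S)$ \cite{ky}.
An injection gives a superinjective self-map of a complex $\CP(S)$, and the central point of \cite{ky} is that this map is onto: surjectivity is obtained locally and then spread by connectivity.

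An injective homomorphism between finitely generated groups is a coarse embedding.
It is therefore natural to ask whether $P(S)$ is {\it coarsely co-Hopfian}, which means that all of its coarse self-embeddings are quasi-isometries.
Poincar\'e duality groups have this property (see \cite{li}).
For $p\geq 2$, however, $P(S)$ is only a duality group, as are free groups and their products, for which the property fails.
Quasi-isometries of mapping class groups are described in \cite{bkmm} and \cite{ham}, quasi-isometric embeddings between those of equal complexity in \cite{bowditch}, and measurable self-embeddings are studied in \cite{gurieva}.
These results do not pass to $P(S)$, which has infinite index and is exponentially distorted in the mapping class group \cite{bfp}.
The closest work known to us is that of Hagen and Sisto \cite{hs}, who use coarsely embedded products of trees as invariants.
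They show for example that, for $n\geq 5$, the braid groups with $n$ strands in genus $2$ and in genus $n$ are not quasi-isometric.
We answer the above question, and determine all coarse embeddings that do not increase the number of strands.

\begin{thm}\label{thm-main}
Let $S=S_{g,p}$ and $S'=S_{h,q}$ with $g,h\geq 2$ and $p\geq q\geq 2$, and let $f\colon P(S)\to P(S')$ be a coarse embedding.
Then $(g,p)=(h,q)$.
After identifying $S'$ with $S$, there is a unique $\gamma\in\Mod^*(S)$ such that $f$ lies at bounded distance from the map $x\mapsto\gamma x\gamma^{-1}$.
\end{thm}

The genera $g$ and $h$ are unrelated, and the distortion of $f$ is arbitrary.
Some restriction on $q$ is needed, because lifting to a $d$-fold covering surface embeds a braid group with $p$ strands into one with $dp$ strands \cite{gg}.
As in \cite{ky}, the main difficulty is surjectivity.

\begin{thm}\label{thm-onto}
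Under the assumptions of Theorem \ref{thm-main}, we have $p=q$, and $f$ is a quasi-isometry.
\end{thm}

A coarse embedding does not visibly send twists to twists, so there is no simplicial map to start from.
We work instead with the dualizing modules, on which $f$ induces a map in the opposite direction.
The annuli containing all marked points can be recognized there through stabilizers.
A local statement on the kernel of this map is then spread by connectivity, on the model of \cite[Section 7]{ky}.
Once $f$ is known to be a quasi-isometry, it yields a superinjective map, and \cite{ky} provides $\gamma$.

The coarse invariance of stabilizers of compactly supported cohomology classes is not our idea.
It is the theory of mobility sets in \cite[Section 6]{margolis}, which to our knowledge goes back to Kleiner; see also \cite{kk}.
Top-dimensional homology was applied to once-punctured mapping class groups by Mosher and Whyte \cite{mosher}.

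We write $B_n(M)$ for the braid group with $n$ strands on a surface $M$.

\begin{cor}\label{cor-braid}
Let $M$ and $N$ be closed orientable surfaces of genus at least 2, and let $n\geq m\geq 2$.
\begin{enumerate}
\item The group $B_n(M)$ coarsely embeds into $B_m(N)$ if and only if $n=m$ and $M$ is homeomorphic to $N$.
In that case every coarse embedding lies at bounded distance from an isomorphism.
\item Let $\Lambda$ and $\Lambda'$ be finitely generated groups quasi-isometric to $B_n(M)$ and $B_m(N)$, respectively.
Then every homomorphism $\Lambda\to\Lambda'$ with finite kernel has image of finite index.
\end{enumerate}
\end{cor}

The corollary is deduced in Section \ref{subsec-cor}, after the preliminary material and an outline of the proofs.

\section{Preliminaries}

\subsection{Notation and terminology}

The marked points of $S$ are $z_1,\ldots,z_p$.
Replacing them by boundary components, as in \cite{ky}, changes none of the groups and complexes below.
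A {\it curve} in $S$ is the isotopy class of a simple closed curve that avoids the marked points and bounds no disk containing fewer than two of them.
An {\it arc} in $S$ is the isotopy class of an embedded path that joins two distinct marked points and avoids the others.
To compare finitely many curves and arcs, we realize them as geodesics for a complete hyperbolic metric of finite area on the complement of the marked points.
The Dehn twist about $\alpha$ is $t_\alpha$.

We use the following facts from \cite{ivanov}.
In a suitable finite index subgroup of $\PMod(S)$, each element $x$ is a product of powers of Dehn twists and of pseudo-Anosov classes on subsurfaces, all with disjoint supports.
A curve fixed by a non-zero power of $x$ can be isotoped off these supports.
The latter statement holds for every multitwist, and a multitwist determines its curves.

Finitely generated groups carry left-invariant word metrics.
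We write $A\approx B$ if two subsets are at finite Hausdorff distance.
A subgroup $H$ lies in a bounded neighborhood of a subgroup $K$ exactly when $H\cap K$ has finite index in $H$.
Thus $H\approx K$ means that $H$ and $K$ are commensurable.
If a group $G$ acts on a set containing $\sigma$, then $G_\sigma$ is the pointwise stabilizer of $\sigma$.

\subsection{Complexes and groups associated to surfaces}

Let $g,p\geq 2$ and $G=P(S)$.
We follow the terminology of \cite{ky}.

\medskip
\noindent{\bf HBCs and HBPs.}
A {\it $k$-HBC} is a curve bounding a disk in $\bar S$ with $k$ marked points.
A {\it $k$-HBP} is a pair $b=\{\beta,\beta'\}$ of distinct disjoint curves, essential in $\bar S$, which bound an annulus $Y_b$ with $k$ marked points.
It is {\it non-separating} if its curves are.
We put $t_b=t_\beta t_{\beta'}^{-1}$; the order of the two curves will not matter.
The twists $t_a$ about HBCs and HBPs belong to $G$, and distinct $a$ give non-commensurable cyclic groups.

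\medskip
\noindent{\bf Complexes $\CP(S)$ and $\CP_n(S)$.}
The vertices of $\CP(S)$ are the HBCs and HBPs, and its simplices are given by disjointness.
The HBCs and non-separating HBPs span the subcomplex $\CP_n(S)$.
A map of vertices is {\it superinjective} if it preserves both disjointness and non-disjointness.

\begin{thm}[{\cite[Corollary 8.15]{ky}}]\label{thm-ky}
If $g,p\geq 2$, then every superinjective map $\CP_n(S)\to\CP(S)$ is induced by an element of $\Mod^*(S)$.
\end{thm}

For $1\leq k\leq p$, let $S_k$ be $\bar S$ marked at $z_1,\ldots,z_k$, and put $G_k=P(S_k)$.
We have $G_1=\pi_1(\bar S)$, and for $k\geq 2$ the Birman exact sequence
\[1\to N_k\to G_k\to G_{k-1}\to 1,\qquad N_k=\pi_1(\bar S\setminus\{z_1,\ldots,z_{k-1}\},z_k).\]
Hence $G$ is torsion-free, of type F and of cohomological dimension at most $p+1$.
It has a finite classifying complex of dimension at most $p+1$ by \cite[Theorem VIII.7.1]{brown}.

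For a finite set $\sigma$ of vertices of $\CP(S)$, let $\sigma^\perp$ be the set of vertices disjoint from every member of $\sigma$; it may meet $\sigma$.
If $a\in\sigma^\perp$, then $t_a\in G_\sigma$.

\begin{lem}\label{lem-perp}
If $\sigma^\perp=\emptyset$, then $G_\sigma$ is trivial.
If $\sigma^\perp=\{a\}$, then $G_\sigma\approx\langle t_a\rangle$.
\end{lem}

\begin{proof}
Suppose that $\sigma^\perp$ is finite.
Take $x\in G_\sigma$ in the finite index subgroup recalled above, and assume that $x$ is pseudo-Anosov on a subsurface $Q$.
The curves of $\sigma$ can be isotoped off $Q$.
By a {\it hole} of $Q$ we mean a marked point in $Q$, or a boundary curve of $Q$ which bounds a disk in $\bar S$ on the side away from $Q$.

If $Q$ has no hole, then it is a $\pi_1$-injective subsurface of $\bar S$ without marked points, and $x$ is non-trivial in $\Mod(\bar S)$.
This is absurd, so $Q$ has a hole.
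Now let $\alpha$ be a non-peripheral curve in $Q$.
Either $\alpha$ is an HBC, or it forms an HBP with its band sum in $Q$ with the hole.
Each such $\alpha$ thus occurs in a member of $\sigma^\perp$, contrary to finiteness.

It follows that $x$ is a multitwist whose curves are disjoint from $\sigma$.
As $x$ is trivial in $\Mod(\bar S)$, it is a product of powers of twists $t_a$ with $a\in\sigma^\perp$ (see \cite[Lemma 2.3]{ky-comm}).
Both assertions follow, since $G$ is torsion-free.
\end{proof}

\subsection{Coarse embeddings}

A map $f\colon G\to G'$ between finitely generated groups is a {\it coarse embedding} if there are non-decreasing functions $\rho_\pm$ tending to infinity with
\[\rho_-(d(x,y))\leq d(f(x),f(y))\leq\rho_+(d(x,y))\quad\text{for all }x,y\in G.\]
It is a quasi-isometry if and only if $f(G)\approx G'$.

\begin{lem}\label{lem-line}
Let $f\colon G\to G'$ be a coarse embedding, and let $u\in G$ and $t\in G'$ have infinite order.
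If $\langle t\rangle$ lies in a bounded neighborhood of $f(\langle u\rangle)$, then $\langle t\rangle\approx f(\langle u\rangle)$.
\end{lem}

\begin{proof}
Choose $m(n)$ so that $f(u^{m(n)})$ is uniformly close to $t^n$.
Then $m\colon\Z\to\Z$ is a coarse embedding, so it is proper and has bounded jumps.
If it sent both ends of $\Z$ to one end, then arbitrarily distant integers would have close images.
Hence $m(\Z)\approx\Z$.
\end{proof}

If $X$ is the universal cover of a finite classifying complex of $G$, then $H^d(G;\F G)=H^d_c(X;\F)$.
We regard this space as a left $G$-module through the action on $X$.
The next lemma is of a standard kind (see \cite{gersten} and \cite{kk}).

\begin{lem}\label{lem-pull}
Let $G$ and $G'$ have finite classifying complexes of dimension at most $d$.
A coarse embedding $f\colon G\to G'$ induces a linear map
\[f^*\colon H^d(G';\F G')\to H^d(G;\F G)\]
with the following properties:
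\begin{enumerate}
\item The map $f^*$ is surjective.
\item For each class $e'$ there are $r>0$ and a finite set $E\subset H^d(G;\F G)$ such that, whenever $y\in G'$ satisfies $f^*(ye')\neq 0$, some $x\in G$ satisfies $d(f(x),y)\leq r$ and $f^*(ye')\in xE$.
\item If $f$ is a quasi-isometry with quasi-inverse $\bar f$, then $\bar f^*$ is the inverse of $f^*$.
\end{enumerate}
\end{lem}

\begin{proof}
We take complexes with one vertex, so that the universal covers $X$ and $X'$ have vertex sets $G$ and $G'$.
These covers are acyclic and cocompact.
By induction on dimension, $f$ therefore extends to a chain map $f_\#$ which sends each cell to a chain within uniformly bounded distance of the images of its vertices.
In the same way, such extensions of two maps at bounded distance are joined by a chain homotopy with the same property.
As $f$ is proper, $f_\#$ acts on finitely supported cochains.
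This defines $f^*$ and proves (3).

Let $Z$ be a subcomplex of $X'$ with $Z^{(0)}\approx f(G)$ which carries the image of $f_\#$.
Choose $\bar f\colon Z^{(0)}\to G$ with $f\circ\bar f$ at bounded distance from the inclusion, and extend it to a chain map from $Z$ to $X$ as above.
The map $\bar f\circ f$ is at bounded distance from the identity, so $H^d_c(Z;\F)\to H^d_c(X;\F)$ is onto.
The restriction $H^d_c(X';\F)\to H^d_c(Z;\F)$ is onto because $\dim X'\leq d$.
This proves (1).

Fix a finitely supported cocycle representing $e'$.
The pullback of its translate by $y$ is supported on cells whose vertices are sent within a fixed distance $r$ of $y$.
These vertices form a set of uniformly bounded diameter.
Only finitely many cochains over $\F$ are supported in a given ball about the identity, and (2) follows.
\end{proof}

\subsection{Outline}

In Section \ref{sec-module}, we describe the module $D(S)=H^{p+1}(P(S);\F P(S))$.
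Each non-zero element has at least $p$ associated disks.
If its stabilizer is infinite, then these disks lie in an annulus, which any two of them determine.
We also attach elements of $D(S)$ to polygons, that is, to simple closed curves through marked points.
A polygon with $m$ edges gives linear relations indexed by an $m$-dimensional grid.

In Section \ref{sec-grid}, we show that an element with $p$ disks cannot take part in relations of the relevant kind when $m<p$.
This is used twice in Section \ref{sec-onto}.
First, it shows that $f^*$ is non-zero on some polygon with $p$ edges.
Second, it shows that the vanishing of $f^*$ spreads from one large ball to all such polygons.
Theorem \ref{thm-onto} follows.

In Section \ref{sec-qi}, we pass from quasi-isometries to superinjective maps, and prove Theorem \ref{thm-main}.

\subsection{Proof of Corollary \ref{cor-braid}}\label{subsec-cor}

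Let $S$ be $M$ with $n$ marked points.
Then $B_n(M)$ is a normal subgroup of $\Mod^*(S)$ containing $P(S)$ with finite index, and similarly for $B_m(N)$.
Assertion (1) thus follows from Theorem \ref{thm-main}.
In assertion (2), a homomorphism with finite kernel is a coarse embedding.
After composing with quasi-isometries, Theorem \ref{thm-onto} shows that its image is at finite Hausdorff distance from $\Lambda'$, and hence has finite index. \qed

\section{The dualizing module of $P(S)$}\label{sec-module}

Throughout this section, $g,p\geq 2$ and $G=P(S)$.
We put $D_k=H^{k+1}(G_k;\F G_k)$ and $D(S)=D_p$.

\subsection{Arcs}

For $k\geq 2$, let $\calc_k$ be the set of arcs in $S_k$ with an end at $z_k$.
The group $\PMod(S)$ acts on $\calc_k$ by forgetting the later points.
Let $U_k$ be the universal cover of $\bar S\setminus\{z_1,\ldots,z_{k-1}\}$, based at a lift of $z_k$.
An arc $c\in\calc_k$ lifts to a path from the base point to a cusp of $U_k$.
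The twist about the boundary of a neighborhood of $c$ is the point push generating the corresponding maximal peripheral subgroup of $N_k$.
This identifies $\calc_k$ with the set of cusps of $U_k$, and with the set of maximal peripheral subgroups of $N_k$.
The latter identification turns the action of $G_k$ into conjugation.

Let $A_k\subset\F[\calc_k]$ be the space of sums of an even number of arcs.
The following is an instance of the extension theorem of Bieri and Eckmann \cite{be}.

\begin{prop}\label{prop-module}
We have $D_1=\F$, and $D_k\cong D_{k-1}\otimes A_k$ with the diagonal action of $G_k$.
Hence $D(S)\cong A_2\otimes\cdots\otimes A_p$ as a $G$-module.
\end{prop}

\begin{proof}
The first assertion holds because $G_1$ is a closed surface group.
Put $N=N_k$ and $Q=G_{k-1}$.
The cohomology $H^*(N;\F N)$ is concentrated in degree one, where it consists of the locally constant functions on the ends of $N$ modulo constants.
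Send such a function to the sum of the maximal peripheral subgroups at whose two ends it takes different values.
This map commutes with conjugation by $G_k$.
Regard $N$ as the fundamental group of a compact surface.
The map is then the restriction, in compactly supported cohomology, from the universal cover of that surface to its boundary.
By Lefschetz duality it is an isomorphism onto $A_k$.

For a cocycle $u$ and $x\in G_k$, put $(x\cdot u)(n)=xu(x^{-1}nx)$.
The rule $u\otimes xN\mapsto x\cdot u$ identifies $H^1(N;\F N)\otimes\F Q$ with $H^1(N;\F G_k)$.
Here $Q$ acts by left multiplication on the second factor.
Right multiplication by $G_k$ acts by conjugation on the first factor and by right multiplication on the second.
Since $Q$ is of type F, the Lyndon--Hochschild--Serre spectral sequence gives the assertion.
\end{proof}

We identify $D(S)$ with this tensor product, on which all of $\PMod(S)$ acts.
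It is a subspace of $\F[\calc_2\times\cdots\times\calc_p]$, so each of its elements has a finite support.

\subsection{Disks and stabilizers}

A {\it $k$-disk} is the isotopy class in $S_k$ of a disk containing $z_1,\ldots,z_k$ in its interior.
There is one $1$-disk, and $p$-disks correspond to $p$-HBCs.
For a $(k-1)$-disk $\Delta$ and $c\in\calc_k$, let $\Delta*c$ be the $k$-disk that contains $c$ and becomes $\Delta$ when $z_k$ is forgotten.
It exists and is unique because collapsing $c$ turns $S_k$ into $S_{k-1}$.
Starting from the $1$-disk, each tuple $(c_2,\ldots,c_k)$ thus determines a $k$-disk, equivariantly.

For $e\in D_k$, let $\Disk(e)$ be the set of $k$-disks determined by the tuples in the support of $e$.
We call them the {\it disks of $e$}.
If a finite sum of elements of $D_k$ is zero, then every disk of one summand is a disk of another summand.

\begin{lem}\label{lem-disks}
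A non-zero element of $D_k$ has at least $k$ disks, and no arc in $S_k$ lies in all of them.
\end{lem}

\begin{proof}
We argue by induction, the case $k=1$ being clear.
Write $e=\sum_c e_c\otimes c$ with $e_c\in D_{k-1}$ and $\sum_ce_c=0$.
At least two of the $e_c$ are non-zero, and the disks of $e$ are the $\Delta*c$ with $\Delta\in\Disk(e_c)$.
We first observe:
\begin{itemize}
\item[($*$)] if $e_c\neq 0$ and $c'\in\calc_k\setminus\{c\}$, then some $\Delta*c$ with $\Delta\in\Disk(e_c)$ does not contain $c'$.
\end{itemize}
Otherwise $c\cup c'$ lies in one component $R$ of the intersection of the interiors of these disks.
A simple closed curve in $R$ bounds a unique disk in $\bar S$, and that disk lies in $R$.
So $R$ is an open disk.
It contains two distinct arcs issuing from $z_k$, and therefore at least three marked points.
An arc in $R$ joining two marked points other than $z_k$ then lies in all disks of $e_c$, contrary to the induction hypothesis.

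Suppose that an arc $c'$ lies in all disks of $e$.
If $z_k$ is not an end of $c'$, then forgetting $z_k$ contradicts the induction hypothesis.
If it is, then we contradict ($*$) by choosing $c\neq c'$ with $e_c\neq 0$.

It remains to count.
Forgetting $z_k$ maps $\Disk(e)$ onto the union of the sets $\Disk(e_c)$, so we are done if that union has at least $k$ members.
Otherwise all non-zero $e_c$ have the same $k-1$ disks.
Choose $c\neq c'$ with $e_c$ and $e_{c'}$ non-zero.
By ($*$), one of these disks satisfies $\Delta*c\neq\Delta*c'$, and again $|\Disk(e)|\geq k$.
\end{proof}

\begin{lem}\label{lem-two}
Two distinct $p$-disks lie in $Y_b$ for at most one $p$-HBP $b$.
\end{lem}

\begin{proof}
Suppose that they lie in both $Y_b$ and $Y_{b'}$.
Their union lies in one component $R$ of the intersection of the open annuli.
If no simple closed curve in $R$ is essential in $\bar S$, then $R$ is an open disk, as in the previous proof.
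This is impossible, because nested $p$-disks are isotopic.
Hence $R$ contains an essential annulus $Y$ containing all marked points.
The complement of $Y$ in $Y_b$ consists of two unmarked annuli, so $\partial Y$ is isotopic to $b$.
It is likewise isotopic to $b'$.
\end{proof}

\begin{prop}\label{prop-stab}
Let $e\in D(S)$ be non-zero with $G_e$ infinite.
Then there is a unique $p$-HBP $b(e)$ with $G_e\approx\langle t_{b(e)}\rangle$, and $Y_{b(e)}$ contains all disks of $e$.
\end{prop}

\begin{proof}
Let $\sigma$ be the set of $p$-HBCs bounding the disks of $e$.
A finite index subgroup of $G_e$ lies in $G_\sigma$, so $\sigma^\perp\neq\emptyset$ by Lemma \ref{lem-perp}.
An HBC in $\sigma^\perp$ would enclose an arc lying in all disks of $e$, which Lemma \ref{lem-disks} excludes.
An HBP disjoint from a $p$-HBC is a $p$-HBP whose annulus contains the corresponding disk.
Since $|\sigma|\geq 2$, Lemma \ref{lem-two} shows that $\sigma^\perp$ consists of a single $p$-HBP $b$.
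Thus $G_\sigma\approx\langle t_b\rangle$, and the same holds for the infinite group $G_e$.
\end{proof}

\subsection{Polygons and frames}

A {\it polygon} is a simple closed curve $C$ in $\bar S$ through $z_1$, which may pass through other marked points.
Let $I(C)$ be the set of indices of the marked points on $C$.
These points cut $C$ into $m=|I(C)|$ open {\it edges} $\epsilon_1,\ldots,\epsilon_m$.
If $C$ is essential in $\bar S$, then a thin annulus around it is bounded by an $m$-HBP, which we denote by $\partial C$.

Let $T$ be $C$ or one of the paths $C\setminus\epsilon_i$, and let $k\in I(C)\setminus\{1\}$.
Starting at $z_k$, follow $T$ in each direction until a marked point of smaller index is reached, if there is one.
Let $x_k(T)\in\F[\calc_k]$ be the sum of the one or two arcs so obtained.
In particular $x_k(C)\in A_k$.

\begin{lem}\label{lem-edges}
With tensor products taken over $k\in I(C)\setminus\{1\}$, we have
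\[\bigotimes_k x_k(C)=\sum_{i=1}^m\bigotimes_k x_k(C\setminus\epsilon_i).\]
\end{lem}

\begin{proof}
For $m=1$, both sides are $1$.
Otherwise let $l=\max I(C)$, and let $c$ and $c'$ be the edges at $z_l$.
Forgetting $z_l$ gives a polygon $\bar C$ in which $c$ and $c'$ merge into one edge $\bar\epsilon$.
For an edge $\epsilon\neq c,c'$, the corresponding summand is that of $\bar C\setminus\epsilon$ tensored with $c+c'$.
The summands for $c$ and $c'$ add up to that of $\bar C\setminus\bar\epsilon$ tensored with $c+c'$.
Induction on $m$ finishes the proof.
\end{proof}

We call $C$ {\it full} if it contains all marked points, and then put
\[e(C)=x_2(C)\otimes\cdots\otimes x_p(C)\in D(S).\]
If $C$ is also essential, then $e(C)$ is fixed by $t_{\partial C}$.
It is non-zero in that case, because the two arcs in each factor are distinct.

A {\it frame} in $S_k$ is a system $\calu=(u_1,\ldots,u_{2g})$ of polygons which meet pairwise only at $z_1$, together contain $z_1,\ldots,z_k$, and cut $\bar S$ into a disk.
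Its {\it type} is the set $I(u_1)$.
We put $e(\calu)=x_2\otimes\cdots\otimes x_k\in D_k$, where $x_l=x_l(u_j)$ for the polygon $u_j$ through $z_l$.
These elements are analogues of familiar generators for the twisted homology of configuration spaces (see \cite{bigelow}).
We order types lexicographically: $I'>I$ if the least element of the symmetric difference belongs to $I'$.

\begin{lem}\label{lem-frames}
The following assertions hold for frames in $S$:
\begin{enumerate}
\item The elements $e(\calu)$ span $D(S)$.
\item Let $\calu$ have type $I$, and put $t=t_{\partial u_1}$.
Then $te(\calu)+e(\calu)$ is a sum of elements $e(\calu')$ with $\calu'$ of type greater than $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal V$ be a frame in $S_{k-1}$.
The lifts of its edges cut $U_k$ into ideal polygons, so they form a connected graph whose vertices are all the cusps.
Hence $A_k$ is spanned by the sums $c+c'$ of the two ends of a lifted edge.
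We can move any lifted edge through the base point by an isotopy of $\mathcal V$ fixing $z_1,\ldots,z_{k-1}$.
The result is a frame in $S_k$ with element $e(\mathcal V)\otimes(c+c')$, in which $z_k$ lies on the chosen edge.
By induction, $e(\mathcal V)\otimes A_k\otimes\cdots\otimes A_p$ is spanned by the elements of frames in $S$ that become $\mathcal V$ in $S_{k-1}$.
The case $k=2$ is assertion (1).

For (2), write $e(\calu)=x_2\otimes\cdots\otimes x_p$.
Then
\[te(\calu)+e(\calu)=\sum_{k=2}^p x_2\otimes\cdots\otimes x_{k-1}\otimes(tx_k+x_k)\otimes tx_{k+1}\otimes\cdots\otimes tx_p.\]
If $k\in I$, then $tx_k=x_k$.
Let $k\notin I$, let $c$ be one of the two arcs in $x_k$, and let $Y$ be the thin annulus around $u_1$.
If $c$ does not end at $z_1$, then it misses $Y$, and $tc=c$.
Otherwise $c$ meets $Y$ only in a terminal segment.
The cusps $c$ and $tc$ then belong to the same component of the preimage of $Y$ in $U_k$.
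The cusps of this component are connected to each other by lifted edges of $u_1$.
So $tx_k+x_k$ is a sum of terms given by lifted edges of $u_1$.
By the first paragraph, the $k$-th summand is a sum of elements of frames whose types agree with $I$ below $k$ and contain $k$.
These types are greater than $I$.
\end{proof}

\begin{defn}
A {\it necklace} is a polygon $C$ with edges $\epsilon_1,\ldots,\epsilon_m$, together with pairwise disjoint curves $w_1,\ldots,w_m$, such that $w_i$ meets $C$ in a single transverse point, which lies in $\epsilon_i$.
For $s\in\Z^m$, we put $t_w^s=t_{w_1}^{s_1}\cdots t_{w_m}^{s_m}$.
\end{defn}

The polygon of a necklace is non-separating.
The curves $w_i$ are pairwise non-isotopic, as their intersection numbers modulo 2 with the edges show.
Each of them intersects both curves of $\partial C$.
Consequently:
\begin{equation}\label{eq-distinct}
\text{the HBPs }\ t_w^s(\partial C),\ s\in\Z^m,\ \text{ are pairwise distinct.}
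\end{equation}

\section{Functions on grids}\label{sec-grid}

An {\it $m$-dimensional grid} is a product of sets $B=B_1\times\cdots\times B_m$, and its {\it size} is $\min_i|B_i|$.
A {\it subgrid} is a product of subsets of the $B_i$, and a {\it box} is a product of two-element subsets.

\begin{defn}
A function from a grid to an $\F$-vector space is {\it balanced} if its sum over every box is zero.
A function $F\colon B\to D(S)$ is {\it admissible} if $F(s)$ and $F(s')$ have at most one disk in common whenever $s\neq s'$.
\end{defn}

A sum of functions, each independent of some coordinate, is balanced.

\begin{prop}\label{prop-grid}
For each $m$ with $1\leq m<p$ there is an integer $M_m\geq 2$ such that every balanced admissible function into $D(S)$ on an $m$-dimensional grid of size at least $M_m$ is zero.
\end{prop}

We prove this together with its consequence in the next dimension.

\begin{lem}\label{lem-continue}
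Let $2\leq m\leq p$, and assume Proposition \ref{prop-grid} for $m-1$.
If a balanced admissible function on an $m$-dimensional grid vanishes on a subgrid of size $M_{m-1}$, then it is zero.
\end{lem}

\begin{proof}
Let $F$ vanish on $B_1'\times\cdots\times B_m'$, and pick $s_1\in B_1\setminus B_1'$.
The function $F(s_1,\cdot)$ on $B_2'\times\cdots\times B_m'$ is admissible.
It is balanced, because $F$ is balanced and $F(s_1',\cdot)$ vanishes there for $s_1'\in B_1'$.
It is therefore zero, and $F$ vanishes on $B_1\times B_2'\times\cdots\times B_m'$.
Now enlarge the remaining factors one at a time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-grid}]
For $m=1$, a balanced function is constant.
A non-zero value has at least two disks by Lemma \ref{lem-disks}, so we can take $M_1=2$.

Let $m\geq 2$, and let $F$ be balanced and admissible on a grid of size at least $n+1$, where $n$ is to be chosen.
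Each disk of $F(s)$ occurs at another point of any box through $s$, and each other point accounts for at most one disk.
Thus every value of $F$ has fewer than $2^m$ disks.

Fix a point $o$ and a subgrid $B'$ with all sides of cardinality $n$ and with $o_i\notin B_i'$ for all $i$.
For $s\in B'$, consider the box spanned by $s$ and $o$.
Let $E_i(s)$ be the set of disks that occur at the points of this box with $i$-th coordinate $o_i$.
It has at most $4^m$ members and does not depend on $s_i$.
Every disk of $F(s)$ belongs to some $E_i(s)$.

If $F(s)\neq 0$, then $F(s)$ has at least $p>m$ disks, so two of them belong to the same $E_i(s)$.
By admissibility, a given pair of disks occurs together at no more than one point.
On a line of $B'$ in the $i$-th direction, there are therefore at most $16^m$ points $s$ such that $F(s)$ has two disks in $E_i(s)$.
It follows that $F$ is non-zero at no more than $m16^mn^{m-1}$ points of $B'$.

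Put $M=M_{m-1}$, and choose $n>m16^mM^m$.
Among the subgrids of $B'$ with all sides of cardinality $M$, the average number of points where $F\neq 0$ is at most $m16^mM^m/n<1$.
So $F$ vanishes on one of them, and $F=0$ by Lemma \ref{lem-continue}.
We may take $M_m=n+1$.
\end{proof}

\section{Surjectivity of coarse embeddings}\label{sec-onto}

Let $f\colon G=P(S)\to G'=P(S')$ be as in Theorem \ref{thm-main}.
We apply Lemma \ref{lem-pull} with $d=p+1$.
If $q<p$, then $H^{p+1}(G';\F G')=0$, whereas $D(S)\neq 0$.
Hence $q=p$, and we have a non-zero linear map
\[f^*\colon D(S')\to D(S).\]
In this section, polygons, frames and necklaces lie in $S'$, while disks lie in $S$.

\begin{lem}\label{lem-adm}
Let $B$ be a grid.
Suppose that we have elements $e_s\in D(S')$ and pairwise distinct HBPs $b_s$ in $S'$, for $s\in B$, such that $f^*(t_{b_s}^ne_s)=f^*(e_s)$ for all $n\in\Z$.
Then the function $s\mapsto f^*(e_s)$ is admissible.
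\end{lem}

\begin{proof}
Suppose that $e=f^*(e_s)$ is non-zero, and put $t=t_{b_s}$.
By Lemma \ref{lem-pull} (2), there are a finite set $E$ and elements $x_n\in G$ such that $f(x_n)$ is uniformly close to $t^n$ and $x_n^{-1}e\in E$.
The infinitely many $x_n$ lie in finitely many cosets $G_ex$, hence in a bounded neighborhood of $G_e$.
So $G_e$ is infinite, and Proposition \ref{prop-stab} and Lemma \ref{lem-line} give
\[\langle t_{b_s}\rangle\approx f(\langle t_{b(e)}\rangle).\]
Thus $b(e)$ determines $b_s$.
Non-zero values at distinct points of $B$ therefore have their disks in distinct annuli, and Lemma \ref{lem-two} applies.
\end{proof}

\subsection{Full polygons}

\begin{prop}\label{prop-full}
There is a full non-separating polygon $C$ with $f^*e(C)\neq 0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-frames} (1), some frame $\calu$ satisfies $f^*e(\calu)\neq 0$.
Choose one whose type $I$ is greatest, and put $m=|I|$.
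If $m=p$, then $C=u_1$ is as required.
Suppose that $m<p$.

The disk obtained by cutting along $\calu$ has two sides corresponding to $u_1$.
Joining matching points of these sides by nested chords, we obtain a necklace $(u_1;w_1,\ldots,w_m)$ whose curves $w_i$ miss $u_2,\ldots,u_{2h}$.
Define
\[F\colon\Z^m\to D(S),\qquad F(s)=f^*(t_w^se(\calu)).\]
By Lemma \ref{lem-edges}, $e(\calu)$ is a sum of $m$ tensors in $\F[\calc_2\times\cdots\times\calc_p]$, the $i$-th of which is fixed by $t_{w_i}$.
Hence $s\mapsto t_w^se(\calu)$ is balanced, and so is $F$.

Let $\mathcal V$ be any frame of type $I$, with first polygon $v_1$, and put $t=t_{\partial v_1}$.
By Lemma \ref{lem-frames} (2) and the choice of $I$, we have $f^*(te(\mathcal V))=f^*e(\mathcal V)$.
Each $t^n\mathcal V$ is again a frame of type $I$ with first polygon $v_1$, so $f^*(t^ne(\mathcal V))=f^*e(\mathcal V)$ for all $n\in\Z$.
We apply this to $\mathcal V=t_w^s\calu$.
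By (\ref{eq-distinct}) and Lemma \ref{lem-adm}, $F$ is admissible.
Proposition \ref{prop-grid} now gives $F=0$, which contradicts $F(0)\neq 0$.
\end{proof}

\subsection{Necklaces}

From now on, all necklaces have full polygons.
To a necklace $\caln=(C;w_1,\ldots,w_p)$ we attach the function
\[F_\caln\colon\Z^p\to D(S),\qquad F_\caln(s)=f^*(t_w^se(C)).\]
It is balanced by Lemma \ref{lem-edges}.
It is admissible by (\ref{eq-distinct}) and Lemma \ref{lem-adm}, since the twist about $t_w^s(\partial C)$ fixes $t_w^se(C)$.
We call $\caln$ {\it null} if $F_\caln=0$.
Two necklaces {\it differ by a move} if, for some $i$, they have the same $\epsilon_j$ and the same $w_j$ for all $j\neq i$.
We write $\caln\sim\caln'$ if $\caln$ and $\caln'$ are joined by a sequence of moves and isotopies.

\begin{lem}\label{lem-move}
If $\caln\sim\caln'$ and $\caln$ is null, then $\caln'$ is null.
\end{lem}

\begin{proof}
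We may assume that $\caln=(C;w)$ and $\caln'=(C';w')$ differ by one move, at the index $i$.
Twisting $C'$ along $w_i'$ changes only its $i$-th edge.
It is thus enough to show that $F_{\caln'}$ vanishes on the $(p-1)$-dimensional grid $\{s_i=0\}$, where $t_w^s=t_{w'}^s$.

Expand $e(C)+e(C')$ by Lemma \ref{lem-edges}.
The two terms which omit the $i$-th edge cancel.
For $j\neq i$, the terms which omit the $j$-th edge are fixed by $t_{w_j}$.
Hence $F_\caln+F_{\caln'}$ is balanced on this grid.
As $F_\caln=0$, the restriction of $F_{\caln'}$ is balanced and admissible, and it vanishes by Proposition \ref{prop-grid}.
\end{proof}

The proof of the next proposition checks connectivity on generators, following Putman \cite{putman}.

\begin{prop}\label{prop-conn}
Every full non-separating polygon $C$ belongs to a necklace $\caln$ such that $\gamma\caln\sim\caln$ for all $\gamma\in\PMod(S')$.
\end{prop}

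\begin{proof}
Number the edges of $C$ cyclically, and let $\Delta$ be a thin rectangle around the path $T=C\setminus\epsilon_p$, with $T$ running horizontally from left to right.
A {\it band} is a strip $v$ outside $\Delta$, attached to its top and bottom sides, such that $\Delta\cup v$ has connected complement.
A band determines disjoint curves $w_1,\ldots,w_p$: the curve $w_i$ crosses $\Delta$ just to the right of the $i$-th marked point of $T$, and closes up along $v$.
Complete $T$ by an edge which leaves $\Delta$ on the right, misses $v$, and returns on the left.
This gives a necklace $\caln(v)$, well defined up to a move at the index $p$.

\begin{claim}\label{claim-band}
Let $v$ and $v'$ be disjoint bands, with $v'$ attached to the right of $v$ on both sides of $\Delta$.
If $\Delta\cup v\cup v'$ has connected complement, then $\caln(v)\sim\caln(v')$.
\end{claim}

\begin{proof}
Choose the last edge to miss both bands.
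For $0\leq j\leq p$, close up $w_1,\ldots,w_j$ along $v$ and $w_{j+1},\ldots,w_p$ along $v'$.
This gives necklaces leading from $\caln(v')$ to $\caln(v)$, with consecutive ones differing by a move.
\end{proof}

Since $C$ is non-separating, there is a band $v$ missing $C$.
Let $\caln=\caln(v)$, with polygon $C$.
Let $\delta$ be a curve which misses $\Delta$ and crosses $v$ once.
The Humphries generators for punctured surfaces \cite[Section 4.4]{fm} show that $\PMod(S')$ is generated by the twists about $w_1,\ldots,w_p$, about the curves missing $\Delta\cup v$, and about $\delta$.
The relation $\sim$ is invariant under $\PMod(S')$, so it suffices to consider these generators.

A twist about $w_i$ changes only the $i$-th edge of $\caln$.
A twist about a curve missing $\Delta\cup v$ changes only the last edge.
Finally, a neighborhood of $\Delta\cup v\cup\delta$ is a one-holed torus, whose complement has genus $h-1\geq 1$.
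Take a non-separating arc in that complement with ends at the two right-hand corners of $\Delta$, and thicken it to a band $v'$.
The pair $(v,v')$ satisfies the hypothesis of Claim \ref{claim-band}, and so does its image $(t_\delta v,v')$ under $t_\delta$.
Hence $\caln\sim\caln(v')\sim\caln(t_\delta v)\sim t_\delta\caln$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-onto}]
We have already seen that $p=q$.
Take $C$ as in Proposition \ref{prop-full}, and take $\caln=(C;w)$ as in Proposition \ref{prop-conn}.
Suppose that $f$ is not a quasi-isometry, so that $G'$ has points arbitrarily far from $f(G)$.
Apply Lemma \ref{lem-pull} (2) to the finitely many elements $t_w^se(C)$ with $s\in\{1,\ldots,M_{p-1}\}^p$.
We obtain $y\in G'$ with
\[F_{y\caln}(s)=f^*(yt_w^se(C))=0\]
for all these $s$.
By Lemma \ref{lem-continue}, the necklace $y\caln$ is null.
Since $y\caln\sim\caln$, Lemma \ref{lem-move} shows that $\caln$ is null.
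This contradicts $f^*e(C)\neq 0$.
\end{proof}

\section{Quasi-isometries and superinjective maps}\label{sec-qi}

Let $g,p\geq 2$ and $G=P(S)$.
The remaining step is the following:

\begin{prop}\label{prop-qi}
For each quasi-isometry $f\colon G\to G$ there is a unique $\gamma\in\Mod^*(S)$ such that $f$ lies at bounded distance from the map $x\mapsto\gamma x\gamma^{-1}$.
\end{prop}

Fix a quasi-inverse $\bar f$ of $f$.
A bijection $\phi$ of a $G$-set $V$ {\it follows $f$} if, for every $v\in V$, the two sets
\[\{\,f(x)^{-1}\phi(xv)\mid x\in G\,\},\qquad\{\,\bar f(x)^{-1}\phi^{-1}(xv)\mid x\in G\,\}\]
are finite.
By Lemma \ref{lem-pull} (2) and (3), the bijection $\bar f^*$ of $D(S)$ follows $f$.

If $\phi$ follows $f$ and $\sigma\subset V$ is finite, then
\begin{equation}\label{eq-stab}
f(G_\sigma)\approx G_{\phi(\sigma)}.
\end{equation}
Indeed, for $x\in G_\sigma$ the restriction of $f(x)^{-1}$ to $\phi(\sigma)$ has only finitely many possibilities, so $f(x)$ lies in one of finitely many cosets $G_{\phi(\sigma)}y$.
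The same argument applies to $\bar f$ and $\phi^{-1}$.

We say that a finite set $\sigma\subset V$ {\it detects} a vertex $a$ of $\CP(S)$ if $G_\sigma\approx\langle t_a\rangle$.
Let $V^+$ be the set of vertices detected by finite subsets of $V$.

\begin{lem}\label{lem-plus}
Let $V$ be $D(S)$ or a $G$-invariant set of vertices of $\CP(S)$, and let $\phi$ be a bijection of $V$ that follows $f$.
Then there is a bijection $\phi^+$ of $V^+$ that follows $f$ and satisfies $f(\langle t_a\rangle)\approx\langle t_{\phi^+(a)}\rangle$ for all $a\in V^+$.
\end{lem}

\begin{proof}
Let $\sigma$ detect $a$.
By (\ref{eq-stab}) and Lemma \ref{lem-line}, the group $G_{\phi(\sigma)}$ is infinite, and any two of its infinite cyclic subgroups are commensurable.
Proposition \ref{prop-stab} in the first case, and Lemma \ref{lem-perp} in the second, show that $\phi(\sigma)$ detects a vertex $\phi^+(a)$.
The relation $f(\langle t_a\rangle)\approx\langle t_{\phi^+(a)}\rangle$ shows that this vertex does not depend on $\sigma$.
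The same construction for $\bar f$ and $\phi^{-1}$ gives the inverse of $\phi^+$.

For $x\in G$, the set $x\sigma$ detects $xa$, so $f(x)^{-1}\phi(x\sigma)$ detects $f(x)^{-1}\phi^+(xa)$.
The former takes finitely many values as $x$ varies, and hence so does the latter.
The inverse is treated in the same way.
\end{proof}

Put $V_1=D(S)^+$, $V_2=V_1\cup V_1^+$ and $V_3=V_2\cup V_2^+$.

\begin{lem}\label{lem-all}
The set $V_3$ contains all vertices of $\CP_n(S)$.
\end{lem}

\begin{proof}
Every $p$-HBP is $\partial C$ for a full essential polygon $C$.
It is detected by $e(C)$, by Proposition \ref{prop-stab}, and so belongs to $V_1$.

Let $a$ be any other vertex of $\CP_n(S)$.
It cuts $S$ into a planar piece $Y$ and a connected piece $R$ of positive genus.
Some $p$-HBP disjoint from $a$ has a curve which is non-peripheral in $R$.
Together with its image under a high power of a pseudo-Anosov class on $R$, it forms a set $\sigma\subset V_1$ whose curves fill $R$.
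If $a$ is a 2-HBC or a 1-HBP, then $Y$ has no non-peripheral curve.
Every curve disjoint from $\sigma$ is then a curve of $a$, so $\sigma^\perp=\{a\}$, and $a\in V_2$ by Lemma \ref{lem-perp}.
In the remaining cases, $Y$ contains a non-peripheral 2-HBC, and we add to $\sigma$ two 2-HBCs which fill $Y$.
Again $\sigma^\perp=\{a\}$, and $a\in V_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-qi}]
Apply Lemma \ref{lem-plus} three times, starting from $\bar f^*$.
The resulting maps agree on overlaps, because each is characterized by the relation $f(\langle t_a\rangle)\approx\langle t_{\phi(a)}\rangle$.
We obtain a bijection $\phi$ of $V_3$ that follows $f$ and satisfies this relation.

Two vertices $a$ and $a'$ are disjoint if and only if a non-zero power of $t_{a'}$ fixes $a$, that is, if and only if $\langle t_{a'}\rangle$ lies in a bounded neighborhood of $G_a$.
By (\ref{eq-stab}), this condition holds for $a,a'\in V_3$ exactly when it holds for $\phi(a),\phi(a')$.
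By Lemma \ref{lem-all}, $\phi$ thus restricts to a superinjective map $\CP_n(S)\to\CP(S)$.
Theorem \ref{thm-ky} gives $\gamma\in\Mod^*(S)$ inducing it.

Choose a finite set $\sigma$ of vertices of $\CP_n(S)$ whose curves fill $S$.
Its pointwise stabilizer in $\Mod^*(S)$ is finite.
For $a\in\sigma$, the vertex $f(x)^{-1}\gamma xa=f(x)^{-1}\phi(xa)$ takes finitely many values as $x$ ranges over $G$.
Hence $f(x)^{-1}\gamma x$ takes finitely many values, and so does $f(x)^{-1}\gamma x\gamma^{-1}\in G$.
This proves existence.

If conjugation by $\gamma$ is at bounded distance from the identity, then $\gamma$ has finitely many $G$-conjugates, so it centralizes a finite index subgroup of $G$.
Such an element is trivial by \cite[Lemma 2.2]{ky-comm}.
Uniqueness follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-onto}, we have $p=q$, and $f$ is a quasi-isometry.
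The quasi-isometry groups of $P(S)$ and $P(S')$ are therefore isomorphic.
By Proposition \ref{prop-qi}, they are $\Mod^*(S)$ and $\Mod^*(S')$.
The maximal ranks of free abelian subgroups of these groups are $3g-3+p$ and $3h-3+p$ by \cite{blm}, so $g=h$.
After identifying $S'$ with $S$, we apply Proposition \ref{prop-qi} to $f$.
\end{proof}

\end{document}
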